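\documentclass[12pt]{article}

\usepackage{amsmath,amssymb}
\usepackage{theorem}

\def\M{{\cal M}}
\def\MM{{\overline{\cal M}}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\Ql{{\overline{\mathbb Q}_\ell}}
\def\F{{\mathbb F}}
\def\cH{{\cal H}}
\def\cV{{\cal V}}
\def\IC{{\rm IC}}
\def\Aut{{\rm Aut}}
\def\End{{\rm End}}
\def\Hom{{\rm Hom}}
\def\qed{{\hfill $\diamond$}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}

{\theorembodyfont{\rmfamily}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}
}

\title{The decomposition theorem for Kontsevich's
compactification of the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\maketitle

\begin{abstract}
Strebel differentials map the Deligne--Mumford space $\MM_{g,n}$
onto the complex of stable ribbon graphs. Keel showed that in general
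this map is not a morphism of complex algebraic varieties. We prove that
it nevertheless satisfies the decomposition theorem, and we find all the
summands. The intersection cohomology of the complex carries a pure Hodge
structure, and Kontsevich's $2$-form satisfies the hard Lefschetz theorem
and the Hodge--Riemann relations on it. As an application we determine
which cycles of stable ribbon graphs lift to $\MM_{g,n}$.
\end{abstract}

\section{Introduction} \label{Sec:intro}

\subsection{Motivation}

Kontsevich~\cite{Kontsevich} proved Witten's conjecture by integrating
products of the classes $\psi_1, \dots, \psi_n$ over a complex of stable
ribbon graphs. This complex is homeomorphic to the quotient $K\MM_{g,n}$
of $\MM_{g,n}$ in which the moduli of the components without marked points
are forgotten. The homeomorphism was established by
Looijenga~\cite{Looijenga}, and later by Zvonkine~\cite{Zvonkine} with the
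help of Strebel differentials on stable curves.

As long as one only integrates $\psi$-classes, nothing is lost in the
projection
$$
\pi : \MM_{g,n} \rightarrow K\MM_{g,n}.
$$
To use ribbon graphs for any other class one has to know more. Which part
of the cohomology of $\MM_{g,n}$ is seen by the graphs? What is the
remaining part? Which cycles of graphs come from cycles in $\MM_{g,n}$?
The last question arises, for instance, in the study of combinatorial
classes, see~\cite{Mondello}.

For a morphism of projective varieties such questions are answered by the
decomposition theorem of Beilinson, Bernstein, Deligne and
Gabber~\cite{BBD}. Looijenga conjectured that $\pi$ is such a morphism,
but Keel (\cite{Keel}, Section~3) proved that for $n=1$ and $g \geq 3$ it
is not a morphism of schemes over $\C$ at all. Thus the theorem does not
apply, and the Hodge theory of projective varieties gives no information
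on $K\MM_{g,n}$.

In this paper we show that the conclusions of both theories hold all the
same, for every $g$ and $n$, and we answer the three questions above. We
do not construct a complex structure on $K\MM_{g,n}$.

\subsection{The main steps of the argument}

Fix $g$ and $n \geq 1$ with $2g-2+n>0$. We write $X$ for the coarse moduli
space of $\MM_{g,n}$, $K$ for $K\MM_{g,n}$, and $d = 3g-3+n$. Cohomology
has rational coefficients unless we say otherwise. Throughout the paper
$$
\Omega = a_1 \psi_1 + \dots + a_n \psi_n \in H^2(K),
$$
where the $a_i$ are arbitrary positive rational numbers. If they are the
squares of the perimeters, $\Omega$ is the class of Kontsevich's $2$-form.
Its pull-backs are denoted by the same letter.

{\bf 1.} Over a field of positive characteristic, the equivalence relation
defining $K$ does have a projective quotient, on which $\Omega$ is ample.

This follows from Keel's semi-ampleness theorem~\cite{Keel}. That theorem
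was used by Zaal~\cite{Zaal} and Choi~\cite{Choi} to construct complete
families of curves in characteristic $p$. We use it to obtain results
over~$\C$.

{\bf 2.} There is no algebraic family joining $K$ to these projective
varieties, so we cannot specialize sheaves on $K$. However, the
endomorphism algebra of $R\pi_*\Q$, together with its action on stalks and
costalks, can be described using only the equivalence relation, which is
algebraic. This algebra does specialize.

The description of such endomorphisms by correspondences is standard,
see Chriss and Ginzburg~\cite{CG} and Corti and Hanamura~\cite{CH}.

{\bf 3.} A direct summand of $R\pi_*\Q$ is given by an idempotent of the
algebra, and whether it is an intersection complex can be read from its
stalks and costalks. In this way the decomposition theorem and the hard
Lefschetz theorem pass from characteristic $p$ to $K$.

This step is the heart of the paper. It works for any projective variety
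mapping to $X$, see Theorem~\ref{Thm:general}.

{\bf 4.} The summands are identified by computing the Euler classes of the
strata. The Hodge--Riemann relations are obtained by approximating $\Omega$
with ample classes.

Both ideas come from the work of de Cataldo and Migliorini~\cite{dCM} on
algebraic maps. For an arbitrary nef class, a decomposition of the
cohomology as a module is provided by Cattani and Kaplan~\cite{CK} and by
Amini, Huh and Larson~\cite{AHL}. Those results involve no quotient space,
so they do not say what the summands are or where they are supported
(cf.~\cite{AHL}, Remark~3.17).

\bigskip

We now state the results. A {\em ghost} of a stable curve is a connected
component of the union of its irreducible components without marked
points. The ghosts and the way they are attached are described by a graph
$\Gamma$, the {\em type} of the curve. Curves of type $\Gamma$ form a
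subset $K_\Gamma \subset K$. If the ghost $w$ has genus $g_w$ and is
attached at $n_w$ points, put
$$
V_\Gamma = \bigotimes_{w}
\; \psi_1 \psi_2 \cdots \psi_{n_w} \cdot H^*(\MM_{g_w,n_w}).
$$
The part of $V_\Gamma$ of cohomological degree $k$ is a representation of
$\Aut\, \Gamma$. It defines a local system $\cV_\Gamma^k$ with finite
monodromy on a dense open subset of $K_\Gamma$. For the type without ghosts
we have $V_\Gamma = \Q$ and $\overline K_\Gamma = K$. Details are given in
Section~\ref{Sec:strata}.

\begin{theorem} \label{Thm:main}
There is an isomorphism
$$
R\pi_* \Q \; \cong \; \bigoplus_{\Gamma, k}
\IC(\overline K_\Gamma, \cV_\Gamma^k)[-k].
$$
In particular,
\begin{equation} \label{Eq:main}
H^m(\MM_{g,n}) \; \cong \; IH^m(K) \; \oplus
\bigoplus_{\Gamma \; \text{\rm with ghosts}} \; \bigoplus_k
IH^{m-k}(\overline K_\Gamma, \cV_\Gamma^k).
\end{equation}
\end{theorem}

\begin{theorem} \label{Thm:Hodge}
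(i)~The decomposition~(\ref{Eq:main}) can be chosen so that the summands
are Hodge substructures. The resulting pure Hodge structure on $IH^m(K)$ is
canonical.

(ii)~For all $r \geq 0$ the map
$\Omega^r : IH^{d-r}(K) \rightarrow IH^{d+r}(K)$ is an isomorphism. The
same holds for $IH^*(\overline K_\Gamma, \cV_\Gamma^k)$, with $d$ replaced
by $\dim K_\Gamma$.

(iii)~Let $u \in IH^{m}(K, \C)$, $m = d-r$, be a nonzero class of type
$(a,b)$ such that $\Omega^{r+1} u = 0$. Then
$$
(-1)^{m(m-1)/2} \; i^{a-b} \int u \, \overline u \, \Omega^r > 0.
$$
\end{theorem}

The first of the following consequences concerns ribbon graphs. The second
one is a statement about $\MM_{g,n}$ alone.

\begin{corollary} \label{Cor:lift}
A rational homology class of the complex of stable ribbon graphs is the
image of a homology class of $\MM_{g,n}$ if and only if it is the image of
an intersection homology class of middle perversity.
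\end{corollary}

\begin{corollary} \label{Cor:injective}
For all $g \geq 1$ and $0 \leq m \leq n$, the multiplication by
$\Omega^{n-m}$ is injective on $H^m(\MM_{g,n})$.
\end{corollary}

\subsection{The organization of the paper}

In Section~\ref{Sec:strata} we describe the strata of $K$, fix our
conventions on intersection complexes, and work out two examples.

In Section~\ref{Sec:charp} we construct the quotient in positive
characteristic.

In Section~\ref{Sec:transfer} we prove the decomposition theorem for an
arbitrary projective variety mapping to $X$.

In Section~\ref{Sec:summands} we deduce Theorem~\ref{Thm:main},
Theorem~\ref{Thm:Hodge}~(ii) and the two corollaries.

In Section~\ref{Sec:Hodge} we prove the rest of Theorem~\ref{Thm:Hodge}.

\section{The strata of Kontsevich's compactification} \label{Sec:strata}

\subsection{Types of stable curves}

In this subsection the ground field is any algebraically closed field. An
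irreducible component of a stable curve is {\em marked} if it carries one
of the $n$ marked points, and {\em unmarked} otherwise.

\begin{definition}
Cut a stable curve at all the nodes where a marked component meets an
unmarked one. It falls into connected pieces of two kinds: {\em marked
pieces} and {\em ghosts}. The {\em type} of the curve is the stable graph
$\Gamma$ with a vertex for every piece, labeled by its arithmetic genus, an
edge for every cut node, and $n$ legs. We denote by $e_\Gamma$ the number
of edges.
\end{definition}

For a vertex $v$, let $g_v$ be its genus and $n_v$ the number of legs and
half-edges at $v$. If $v$ is a marked piece, let
$U_v \subset \MM_{g_v,n_v}$ be the open set of curves each of whose
components carries a leg. Put
$$
U_\Gamma = \prod_{\text{marked pieces } v} U_v, \qquad
G_\Gamma = \prod_{\text{ghosts } w} \MM_{g_w,n_w}.
$$
Denote by $K_\Gamma$ the coarse space of $U_\Gamma/\Aut\,\Gamma$. It is an
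irreducible quasi-projective variety. A curve of type $\Gamma$ determines a
point of $K_\Gamma$.

\begin{definition}
Two stable curves are {\em equivalent} if they have the same type $\Gamma$
and determine the same point of $K_\Gamma$.
\end{definition}

In other words, they become isomorphic when each ghost is contracted to a
point labeled by its genus. Over $\C$ this is the equivalence relation that
defines $K$ in~\cite{Kontsevich, Looijenga, Zvonkine}.

\begin{proposition} \label{Prop:strata}
The curves of type $\Gamma$ form a smooth locally closed substack of
$\MM_{g,n}$ of codimension $e_\Gamma$, isomorphic to
$(U_\Gamma \times G_\Gamma)/\Aut\,\Gamma$. Its normal bundle is the sum,
over the edges, of the tensor products of the tangent lines to the two
branches. The types can be ordered so that the union of the substacks in
any initial segment is closed.
\end{proposition}

\paragraph{Proof.}
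Let $\gamma(C)$ be the total degree of the dualizing sheaf on the unmarked
components of $C$. It depends only on the type, and by stability each
unmarked component contributes a positive amount. In a versal deformation
of $C$, the nearby curves are obtained by smoothing some of the nodes. If
no cut node is smoothed, the type does not change. If a cut node is
smoothed, an unmarked component is absorbed by a marked one, and $\gamma$
strictly decreases.

Thus the locus of type $\Gamma$ is locally the coordinate subspace on which
the cut nodes persist. A curve of this type can be cut according to
$\Gamma$ in only one way up to $\Aut\,\Gamma$. This gives the first two
assertions. For the last one, order the types by decreasing $\gamma$. \qed

\bigskip

We write $X_\Gamma \subset X$ for the locus of curves of type $\Gamma$.

\subsection{Intersection complexes}

Now we work over $\C$. The space $K$ is compact and Hausdorff, and is
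homeomorphic to the complex of stable ribbon graphs with fixed perimeters,
which is a finite polyhedron~\cite{Looijenga, Zvonkine}. It is the disjoint
union of the locally closed subsets $K_\Gamma$. Over each of them $\pi$ is
a proper morphism of algebraic varieties $X_\Gamma \rightarrow K_\Gamma$.
Only the way these subsets fit together fails to be algebraic.

Let $q: U_\Gamma \rightarrow K_\Gamma$ be the quotient map, and let
$\Psi_\Gamma \in H^{2e_\Gamma}(G_\Gamma)$ be the product of all the
$\psi$-classes of all the ghosts. Then
$V_\Gamma = \Psi_\Gamma \cdot H^*(G_\Gamma)$, and we put
$$
\cV_\Gamma^k = (q_* \Q \otimes V_\Gamma^k)^{\Aut\,\Gamma}.
$$
On a dense open subset of $K_\Gamma$ this is a local system (possibly
zero).

By a {\em stratification} of $K$ we mean a finite partition into smooth
connected locally closed algebraic subvarieties of the varieties
$K_\Gamma$, ordered so that the union of any initial segment is closed. The
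inclusion of a stratum $T$ is denoted by $i_T$. All dimensions are complex.

\begin{definition} \label{Def:IC}
Let $L$ be a local system on a stratum $S$. A bounded complex of sheaves
$I$ on $K$ is the {\em intersection complex} $\IC(\overline S, L)$ if
$i_S^* I = L$ and, for every stratum $T \neq S$,
\begin{equation} \label{Eq:IC}
\begin{array}{ll}
\cH^k(i_T^* I) = 0 & \text{ for } k \geq \dim S - \dim T, \\[2pt]
\cH^k(i_T^! I) = 0 & \text{ for } k \leq \dim S - \dim T.
\end{array}
\end{equation}
Its hypercohomology is denoted by $IH^*(\overline S, L)$.
\end{definition}

Such a complex is supported on $\overline S$. Indeed, suppose it is not,
and let $T$ be the last stratum containing a point $y \notin \overline S$
with $I_y \neq 0$. Near $y$ the complex is supported on $T$, so
$i_T^! I = i_T^* I$ there, and~(\ref{Eq:IC}) forces both to vanish.

Conditions~(\ref{Eq:IC}) are the usual characterization of the intermediate
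extension (\cite{BBD}, 1.4.24 and~2.1.9; \cite{GM}), which is purely
topological. They determine $I$, which is given by Deligne's formula and
lives in degrees $\geq 0$. For the dense stratum and $L=\Q$ we obtain the
complex $\IC_K$. It computes the Goresky--MacPherson intersection
cohomology of the polyhedron $K$.

\subsection{Two examples}

The examples illustrate Theorem~\ref{Thm:main} and are not used in its
proof.

\begin{example}
The product $\psi_1 \cdots \psi_m$ vanishes on $\MM_{0,m}$, which has
dimension $m-3$. Hence a type with a ghost of genus $0$ contributes
nothing. In particular $IH^*(K\MM_{0,n}) = H^*(\MM_{0,n})$. In this case
the map $\pi$ is algebraic~\cite{Boggi}.
\end{example}

\begin{example}
Let $(g,n) = (2,1)$. The Betti numbers of $\MM_{2,1}$ in degrees
$0,2,4,6,8$ are $1,3,5,3,1$, and the odd ones vanish~\cite{Getzler}. Apart
from the type without ghosts, three types have all their ghosts of positive
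genus.

In the first one, a ghost of genus $1$ is attached at one point to a marked
piece of genus $1$. The space $V_\Gamma$ is a line in degree $2$. The
closure $\overline K_\Gamma$ is $\MM_{1,2}$ with one rational curve
contracted, and its even intersection Betti numbers are $1,1,1$.

In the other two types the marked piece is a sphere with three special
points. It is attached either to two ghosts of genus $1$, or twice to a
single ghost of genus $1$. In both cases $K_\Gamma$ is a point and
$V_\Gamma$ is an invariant line in degree $4$.

Thus the even Betti numbers of $IH^*(K\MM_{2,1})$ are $1,2,2,2,1$.
\end{example}

\section{The quotient in positive characteristic} \label{Sec:charp}

In this section $\F$ is an algebraic closure of a finite field. The
subscript $\F$ marks the objects of Section~\ref{Sec:strata} constructed
over this field.

\subsection{Keel's results}

\begin{theorem}{\rm (\cite{Keel}, Theorem~0.4)} \label{Thm:Keel}
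In any characteristic the classes $\psi_i$ are nef, and they have positive
degree on every complete irreducible curve in $\MM_{g,n}$ that meets
$\M_{g,n}$. Over $\F$ they are semi-ample.
\end{theorem}

Keel states this for the logarithmic dualizing sheaf on the universal curve
over $\MM_{g,n-1}$, whose class is $\psi_n$. The remaining cases
$(g,n) = (0,3)$ and $(1,1)$ are trivial.

\begin{proposition} \label{Prop:charp}
There is a morphism $\pi_\F : X_\F \rightarrow P$ onto a projective variety
with the following properties.

(i)~Its fibers are the equivalence classes.

(ii)~The class $\Omega$ is the pull-back of an ample class on $P$.

(iii)~For each type $\Gamma$, it induces a universal homeomorphism of
$K_{\Gamma,\F}$ onto a locally closed subvariety of $P$.
\end{proposition}

\paragraph{Proof.}
Let $\pi_\F$ be the morphism with connected fibers associated with the
semi-ample class $\Omega$. It satisfies~(ii).

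Consider a complete irreducible curve $B \subset X_\F$. Its general point
has a certain dual graph, and a finite cover of $B$ maps to the product of
the moduli spaces at the vertices of this graph. Its image in each factor
meets the locus of smooth curves. The class $\psi_i$ is pulled back from
the factor carrying the $i$th point. By Theorem~\ref{Thm:Keel}, we have
$\Omega \cdot B = 0$ if and only if the projections to all the factors
carrying marked points are constant. This means exactly that $B$ lies in a
single equivalence class.

Every equivalence class is an image of some $G_\Gamma$, so it is connected
and projective. The same is true of the fibers of $\pi_\F$. Any two points
of a connected projective variety are joined by a chain of complete curves.
This proves~(i).

Restrict $\pi_\F$ to $U_\Gamma \times \{ z \}$ for a point
$z \in G_\Gamma$. By~(i), the result is independent of $z$ and invariant
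under $\Aut\,\Gamma$. It therefore defines an injective morphism
$K_{\Gamma,\F} \rightarrow P$. By Proposition~\ref{Prop:strata},
$X_{\Gamma,\F}$ is the difference of two closed unions of fibers, so its
image in $P$ is locally closed. The variety $X_{\Gamma,\F}$ is proper over
this image, and hence so is $K_{\Gamma,\F}$. A proper bijective morphism of
varieties over $\F$ is a universal homeomorphism. \qed

\subsection{The decomposition theorem: a review}

Fix a prime $\ell$ different from the characteristic. We ignore Tate twists
in $\ell$-adic cohomology.

\begin{theorem}{\rm (\cite{BBD}, 5.3.8, 5.4.5, 5.4.10)} \label{Thm:BBD}
Let $\varphi: Y \rightarrow P$ be a morphism of projective varieties over
$\F$, where $Y$ is irreducible with at most quotient singularities. Put
$A = R\varphi_* \Ql$.

(i)~The complex $A$ is a finite direct sum of complexes $\IC(Z,L)[-j]$,
where $Z \subset P$ is closed and irreducible and $L$ is an irreducible
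local system on a smooth dense open subset of $Z$.

(ii)~For each of these summands, the $r$th power of an ample class on $P$
gives an isomorphism $IH^{\dim Z - r}(Z,L) \rightarrow IH^{\dim Z+r}(Z,L)$.

(iii)~The $r$th power of an ample class on $Y$ gives an isomorphism of
perverse cohomology sheaves
${}^p\cH^{\dim Y - r}(A) \rightarrow {}^p\cH^{\dim Y + r}(A)$.
\end{theorem}

\section{From positive characteristic to ribbon graphs} \label{Sec:transfer}

Here we prove the following statement.

\begin{theorem} \label{Thm:general}
Let $f: Z \rightarrow X$ be a morphism from an irreducible complex
projective variety. For a suitable stratification of $K$, the complex
$R(\pi f)_* \IC_Z$ is a finite direct sum of complexes
$\IC(\overline S, L)[-j]$, where $S$ is a stratum and $L$ is an irreducible
local system. For each summand and each $r \geq 0$, the map
$$
\Omega^r: IH^{\dim S - r}(\overline S, L) \rightarrow
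IH^{\dim S + r}(\overline S, L)
$$
is an isomorphism.
\end{theorem}

Choose a projective resolution of singularities $Y \rightarrow Z$. Let
$N = \dim Y$, let $\varphi: Y \rightarrow K$ be the composed map, and put
$$
A = R\varphi_* \Q_Y.
$$
By the usual decomposition theorem for $Y \rightarrow Z$, the complex
$R(\pi f)_* \IC_Z$ is a direct summand of $A$. So it suffices to study the
direct summands of $A$.

\subsection{The algebra of correspondences}

For a subvariety $T \subset K_\Gamma$, the set $Y_T = \varphi^{-1}(T)$ is a
locally closed subvariety of $Y$, and $\varphi_T: Y_T \rightarrow T$ is a
proper algebraic morphism. Denote by $\iota_T$ the inclusion of $Y_T$ into
$Y$. Base change gives
\begin{equation} \label{Eq:basechange}
i_T^* A = R\varphi_{T*} \, \Q, \qquad
i_T^! A = R\varphi_{T*} \, \iota_T^! \, \Q_Y.
\end{equation}
The right-hand sides are algebraically constructible. Therefore we can fix
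a stratification of $K$ such that both complexes have locally constant
cohomology sheaves on every stratum.

Choose a point $y_T$ in each stratum and let $F_T = \varphi^{-1}(y_T)$.
Since $T$ is smooth, we have
\begin{equation} \label{Eq:stalks}
\cH^k(i_T^* A)_{y_T} = H^k(F_T), \qquad
\cH^k(i_T^! A)_{y_T} = H^{k + 2\dim T}_{F_T}(Y).
\end{equation}

Let $R \subset Y \times Y$ be the set of pairs of points with the same
image in $K$. It is constructible, and it is closed in the classical
topology because $K$ is Hausdorff. Hence it is a projective variety. We
write $p_i$ and $p_{ij}$ for the projections from powers of $Y$.

\begin{proposition} \label{Prop:convolution}
The endomorphism algebra $E = \End(A)$ in the derived category is
isomorphic to $H^{2N}_R(Y \times Y)$ with the product
$$
u \cdot v = p_{13*} (p_{12}^* u \cup p_{23}^* v).
$$
Its actions on $H^*(Y)$, $H^*(F_T)$ and $H^*_{F_T}(Y)$ are all given by
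$$
u \cdot x = p_{1*}(u \cup p_2^* x).
$$
The same holds in $\ell$-adic cohomology for a morphism from a smooth
projective variety to a projective variety over $\F$.
\end{proposition}

For $x \in H^*(F_T)$, the class $u$ is first restricted to $F_T \times Y$,
where it is supported on $F_T \times F_T$.

\paragraph{Proof.}
By adjunction, proper base change and duality for $p_1 : R \rightarrow Y$,
$$
\Hom(A,A) = \Hom(\varphi^* R\varphi_* \Q_Y, \Q_Y)
= \Hom(Rp_{1*} \Q_R, \Q_Y) = \Hom(\Q_R, p_1^! \Q_Y).
$$
The last group is $H^{2N}_R(Y \times Y)$, because $Y$ is an oriented
manifold of real dimension $2N$. The formulas for the product and for the
actions are those of~\cite{CG}, Section~8.6 and~\cite{CH}, Section~2. Their
proofs use only base change, the projection formula and duality. They do
not involve any algebraic structure on the target. \qed

\bigskip

In particular, $E$ is finite-dimensional. Idempotents split in the bounded
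derived category~\cite{BS}. Hence every direct summand of $A$ is a finite
direct sum of complexes $eA$, where $e \in E$ is a primitive idempotent.

\subsection{Reduction modulo $p$}

The point of Proposition~\ref{Prop:convolution} is that the space $K$ has
disappeared from the formulas. Everything that remains can be reduced
modulo a prime.

\begin{proposition} \label{Prop:reduction}
There is a reduction $Y_\F \rightarrow X_\F$ of the map $Y \rightarrow X$
to the algebraic closure $\F$ of a finite field, with $Y_\F$ smooth, that
has the following properties. Let $A_\F$ be the direct image of $\Ql$ on
the variety $P$ of Proposition~\ref{Prop:charp}.

(i)~The reductions $T_\F$ of the strata are smooth and connected, with
$\dim T_\F = \dim T$. They map by universal homeomorphisms onto the members
of a partition of $P$ into locally closed subsets. The complexes
$i_T^* A_\F$ and $i_T^! A_\F$ have lisse cohomology sheaves on $T_\F$.

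(ii)~There is an isomorphism of algebras $E \otimes \Ql \cong \End(A_\F)$.
It is compatible with isomorphisms of the graded modules $H^*(Y)$,
$H^*(F_T)$ and $H^*_{F_T}(Y)$, tensored with $\Ql$, with their counterparts
over $\F$. The first of these isomorphisms respects cup products and the
class $\Omega$.
\end{proposition}

\paragraph{Proof.}
Choose a finitely generated subring $B \subset \C$ over which $Y$, the map
$Y \rightarrow X$, the variety $R$, the strata, the points $y_T$ and the
maps $\varphi_T$ are defined. We invert $\ell$ and the orders of all the
finite groups involved, so that the formation of coarse spaces commutes
with base change.

After inverting one more element of $B$, the schemes $Y$ and $T$ are smooth
over $B$ with geometrically connected fibers. Moreover, in every geometric
fiber the strata form a partition of the varieties $K_\Gamma$, the sets
$Y_T$ and $F_T$ are the preimages of $T$ and $y_T$, and $R$ is the set of
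pairs of points with equivalent images. Indeed, these are equalities of
constructible sets which hold in the generic fiber.

Next we apply the generic base change theorem (\cite{Deligne},
Th\'eor\`eme~1.9). After a further localization of $B$, the right-hand
sides of~(\ref{Eq:basechange}) have lisse cohomology sheaves on $T$ and
their formation commutes with base change on $B$. Likewise, we may assume
that each of the finitely many cohomology groups with supports that occur
in Proposition~\ref{Prop:convolution} is the fiber of a lisse sheaf on
${\rm Spec}\, B$ whose formation commutes with base change. Pull-backs, cup
products and integration along the smooth proper factor $Y$ are morphisms
of these sheaves.

Let $\F$ be an algebraic closure of the residue field of $B$ at a maximal
ideal. A universal homeomorphism does not change the \'etale topology, so
(i) follows from Proposition~\ref{Prop:charp}~(iii) and from base change
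over~$\F$.

The scheme ${\rm Spec}\, B$ is connected, so the fiber functors on lisse
sheaves at the geometric points $\C$ and $\F$ are isomorphic. By
Proposition~\ref{Prop:charp}~(i), $R_\F$ is the underlying set of
$Y_\F \times_P Y_\F$. Now (ii) follows from
Proposition~\ref{Prop:convolution}, applied once over $\C$ and once over
$\F$, and from the comparison of singular and \'etale cohomology. \qed

\subsection{Proof of Theorem~\ref{Thm:general}}

Let $e \in E$ be a primitive idempotent. We must show that $eA$ is a
shifted intersection complex of an irreducible local system and that it
satisfies the hard Lefschetz theorem. In $E \otimes \Ql$ write
$e = e_1 + \dots + e_s$, a sum of orthogonal primitive idempotents.

{\bf 1. The idempotents $e$ and $e_\alpha$ kill the same rational modules.}

Let $M$ be a finite-dimensional $E$-module, and fix $\alpha$. We claim that
$eM = 0$ if and only if $e_\alpha (M \otimes \Ql) = 0$.

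One implication is obvious. Suppose $eM \neq 0$. The algebra $eEe$ is
local, and its only simple module is its residue division algebra $D$.
Hence $D$ is a composition factor of $eM$. The kernel of
$eEe \otimes \Ql \rightarrow D \otimes \Ql$ is nilpotent, so it does not
contain the idempotent $e_\alpha$. Thus $e_\alpha$ acts nontrivially on
$D \otimes \Ql$, and therefore on $M \otimes \Ql$.

{\bf 2. The summands over $\F$.}

By Proposition~\ref{Prop:reduction}~(ii), $e_\alpha A_\F$ is an
indecomposable summand of $A_\F$. By Theorem~\ref{Thm:BBD}~(i) and the
Krull--Schmidt theorem, it has the form $\IC(Z_\alpha, L_\alpha)[-j]$.

Its cohomology sheaves are lisse on the strata. So the set where its stalks
do not vanish is a union of strata, and one of them, say $S_\F$, is open
and dense in $Z_\alpha$. On $S_\F$ the complex $e_\alpha A_\F[j]$ is
concentrated in degree $0$, and on all other strata it
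satisfies~(\ref{Eq:IC}). Indeed, for an intersection complex these
conditions hold at the generic point of each stratum, and the sheaves in
question are lisse.

These conditions determine the pair $(S,j)$: the stratum $S$ is the only
one on which $i^*$ and $i^!$ of $e_\alpha A_\F$ are both nonzero in a common
degree, and $j$ is that degree. Apply Step~1 to the
modules~(\ref{Eq:stalks}). We find that $(S,j)$ is the same for all
$\alpha$.

{\bf 3. The summand over $\C$.}

By Step~1 again, $e$ kills exactly those modules~(\ref{Eq:stalks}) that are
killed by $e_\alpha$. The cohomology sheaves of $i_T^*(eA)$ and $i_T^!(eA)$
are local systems on the connected stratum $T$, and their fibers at $y_T$
are the images of $e$ in these modules. Hence $eA[j]$ restricts to a local
system $L$ in degree $0$ on $S$, and satisfies~(\ref{Eq:IC}) on all other
strata. In other words,
$$
eA = \IC(\overline S, L)[-j].
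$$

{\bf 4. The local system is irreducible.}

Since $S$ is open in the support of $eA$, we have
$i_S^!(eA) = i_S^*(eA)$. Therefore $L$ is a direct summand of the image of
the natural map
$$
\cH^j(R\varphi_{S*} \, \iota_S^! \Q_Y) \rightarrow
\cH^j(R\varphi_{S*} \, \Q).
$$
Only algebraic maps occur here. By~\cite{Saito}, this is a morphism of
graded-polarizable variations of mixed Hodge structure. As $Y$ is smooth
and $\varphi_S$ is proper, the source has weights $\geq j$ and the target
has weights $\leq j$. The image is thus a polarizable variation of pure
Hodge structure, and its local system is semisimple (\cite{HodgeII},
4.2.6). So $L$ is semisimple. Since $eA$ is indecomposable, $L$ is
irreducible.

{\bf 5. The hard Lefschetz theorem.}

The class $\Omega$ comes from $K$, so it commutes with the action of $E$ on
$H^*(Y)$. By Proposition~\ref{Prop:reduction}~(ii) we have isomorphisms of
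graded $\Ql[\Omega]$-modules
$$
IH^{*-j}(\overline S, L) \otimes \Ql
\; \cong \; \bigoplus_\alpha e_\alpha H^*(Y_\F, \Ql)
\; \cong \; \bigoplus_\alpha IH^{*-j}(Z_\alpha, L_\alpha).
$$
By Step~2, all the $Z_\alpha$ have dimension $\dim S$. By
Proposition~\ref{Prop:charp}~(ii), $\Omega$ is ample on $P$. It remains to
apply Theorem~\ref{Thm:BBD}~(ii). \qed

\section{The summands for $\MM_{g,n}$} \label{Sec:summands}

\subsection{Proof of Theorem~\ref{Thm:main}}

The variety $X$ has quotient singularities, so $\IC_X = \Q_X$. Put
$A_X = R\pi_*\Q_X$. Theorem~\ref{Thm:general} for $Z=X$ gives
\begin{equation} \label{Eq:abstract}
A_X \cong \bigoplus_\beta \IC(\overline S_\beta, L_\beta)[-j_\beta].
\end{equation}
Fix a type $\Gamma$ and denote by $i_\Gamma$ the inclusion of $K_\Gamma$.
We will find the terms with $S_\beta \subset K_\Gamma$.

{\bf 1. The restriction and the corestriction to $K_\Gamma$.}

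By Proposition~\ref{Prop:strata}, base change and the Thom isomorphism,
\begin{align*}
\cH^k(i_\Gamma^* A_X) & =
\bigl( q_*\Q \otimes H^k(G_\Gamma) \bigr)^{\Aut\,\Gamma}, \\
\cH^k(i_\Gamma^! A_X) & =
\bigl( q_*\Q \otimes H^{k-2e_\Gamma}(G_\Gamma) \bigr)^{\Aut\,\Gamma}.
\end{align*}
The natural map $i_\Gamma^! A_X \rightarrow i_\Gamma^* A_X$ is the
multiplication by the Euler class of the normal bundle, that is, by
$$
\prod_{\text{edges}} (-\psi' - \psi''),
$$
where $\psi'$ lives on the marked piece and $\psi''$ on the ghost. The
classes $\psi'$ are pulled back from $U_\Gamma$, so they vanish on the
fibers $\{ u \} \times G_\Gamma$. On cohomology sheaves the map is
therefore the multiplication by $\pm \Psi_\Gamma$, and
\begin{equation} \label{Eq:image}
{\rm Im} \bigl( \cH^k(i_\Gamma^! A_X) \rightarrow
\cH^k(i_\Gamma^* A_X) \bigr) = \cV_\Gamma^k.
\end{equation}

{\bf 2. Only the dense stratum of $K_\Gamma$ occurs.}

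If $S_\beta \subset K_\Gamma$, the corresponding summand gives a nonzero
subsheaf of $\cH^{j_\beta}(i_\Gamma^* A_X)$ supported on
$\overline S_\beta$. Since the map $q$ is open, the support of a nonzero
local section of $q_*\Q \otimes H^*(G_\Gamma)$ has nonempty interior in
$K_\Gamma$. Hence $S_\beta$ is the open dense stratum $S$ of $K_\Gamma$.

{\bf 3. Conclusion.}

Now compute the image~(\ref{Eq:image}) over $S$ using~(\ref{Eq:abstract}).
A term with $S_\beta \neq S$ contributes nothing, because by~(\ref{Eq:IC})
its restriction and its corestriction to $S$ live in disjoint ranges of
degrees. A term with $S_\beta = S$ contributes $L_\beta$ in degree
$j_\beta$. Thus $\cV_\Gamma^k|_S$ is the direct sum of the $L_\beta$ with
$S_\beta = S$ and $j_\beta = k$. \qed

\bigskip

Theorem~\ref{Thm:Hodge}~(ii) now follows from the second assertion of
Theorem~\ref{Thm:general}.

\subsection{Two corollaries}

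\paragraph{Proof of Corollary~\ref{Cor:lift}.}
The pull-back $\pi^*$ is induced by the morphism $\Q_K \rightarrow A_X$
corresponding to $1 \in H^0(X)$. If $\Gamma$ has ghosts, $V_\Gamma$ lives
in degrees $\geq 2e_\Gamma > 0$, so the summands attached to $\Gamma$ have
no hypercohomology in degree $0$. Hence the morphism takes values in the
summand $\IC_K$, and $\pi^*$ factors as
$$
H^m(K) \rightarrow IH^m(K) \hookrightarrow H^m(X),
$$
where the first arrow is the canonical one. Dually, $\pi_*$ is a surjection
$H_m(X) \rightarrow IH_m(K)$ followed by the canonical map to $H_m(K)$.
\qed

\paragraph{Proof of Corollary~\ref{Cor:injective}.}
The decomposition~(\ref{Eq:main}) is compatible with the multiplication by
$\Omega$. The summand $(\Gamma,k)$ satisfies the hard Lefschetz theorem
with respect to the degree $c = k + \dim K_\Gamma$. On this summand
$\Omega^{c-m}$ is thus injective in each degree $m \leq c$, and it suffices
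to check that $c \geq n$.

If there are no ghosts, then $c = 3g-3+n \geq n$. Otherwise let $s$ be the
number of marked pieces. Each of them is adjacent to an edge, and each edge
is adjacent to exactly one of them. So $e_\Gamma \geq s$, and
$$
c \; \geq \; 2e_\Gamma + \sum_{\text{marked pieces } v} (3g_v - 3 + n_v)
\; \geq \; 2e_\Gamma - 3s + n + e_\Gamma \; \geq \; n.
$$
\qed

\bigskip

One cannot replace $n-m$ by $n-m+1$ in the corollary. For $n \geq 2$, the
divisor of curves whose marked points all lie on a rational tail is killed
by $\Omega^{n-1}$, because $\dim \MM_{0,n+1} = n-2$.

\section{Hodge theory} \label{Sec:Hodge}

\subsection{The Hodge structure}

\paragraph{Proof of Theorem~\ref{Thm:Hodge}~(i).}
Since $X$ is a rational homology manifold,
Proposition~\ref{Prop:convolution} applies to $X$ itself. With
$R \subset X \times X$ the equivalence relation, we have
$$
E_X = \End(A_X) = H^{2d}_R(X \times X)(d).
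$$
This is a mixed Hodge structure. It is dual to $H^{2d}(R)(d)$ and $R$ is
projective, so its weights are $\geq 0$. The product and the action on
$H^*(X)$ are morphisms of mixed Hodge structures.

The radical of $E_X$ is the kernel of the trace form of the regular
representation, and this form is a morphism of mixed Hodge structures.
Hence the semisimple quotient $\overline E_X$ is a self-dual mixed Hodge
structure with weights $\geq 0$. It is therefore pure of weight $0$, and
$W_0 E_X \rightarrow \overline E_X$ is onto. Let $E_X'$ be the subalgebra
of rational classes of type $(0,0)$ in $W_0 E_X$. Because $W_0 E_X$ is
polarizable, every rational class of type $(0,0)$ in $\overline E_X$ lifts
to $E_X'$.

Consider the projectors $\varepsilon_{\Gamma,k}$ onto the summands of
Theorem~\ref{Thm:main}. Different summands have no indecomposable factor in
common, so the images of the projectors in $\overline E_X$ are central
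idempotents. The Hodge structure makes the circle act on
$\overline E_X \otimes {\mathbb R}$ by algebra automorphisms. A connected
group fixes the finitely many central idempotents, so these are of type
$(0,0)$. The kernel of $E_X' \rightarrow \overline E_X$ is nilpotent. Hence
they lift to orthogonal idempotents $\varepsilon'_{\Gamma,k} \in E_X'$ with
sum~$1$.

The unit $\sum \varepsilon'_{\Gamma,k} \, \varepsilon_{\Gamma,k}$
conjugates one system of idempotents into the other. So the
$\varepsilon'_{\Gamma,k}$ also define a decomposition as in
Theorem~\ref{Thm:main}, and they act on $H^*(X)$ by morphisms of Hodge
structures. Two systems of lifts in $E_X'$ are conjugate, by the same
formula, by a unit of $E_X'$. Since $\End(\IC_K) = \Q$, they induce the
same Hodge structure on $IH^*(K)$. \qed

\bigskip

The projectors we have found are Hodge classes. We do not know whether they
are algebraic.

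\subsection{The Hodge--Riemann relations}

Fix a decomposition into Hodge substructures, and normalize the inclusion
$\IC_K \rightarrow A_X$ to be the identity on the dense stratum. The
Poincar\'e pairing of $X$ then restricts to the intersection pairing on
$IH^*(K)$. Indeed, both are given by morphisms from $\IC_K$ to its shifted
dual, and such a morphism is determined by its restriction to the dense
stratum.

\paragraph{Proof of Theorem~\ref{Thm:Hodge}~(iii).}
Write $H = H^*(X) = \bigoplus_j H_j$, where $H_j$ is the sum of the
summands with $k + \dim K_\Gamma = d + j$. In particular
$IH^*(K) \subset H_0$. Let $\eta$ be an ample class on $X$.

{\bf 1. The filtration by $j$ is determined by $\Omega$.}

Call a cyclic graded $\Q[\Omega]$-module of finite dimension a {\em
string}. By Theorem~\ref{Thm:Hodge}~(ii), $H_j$ is a sum of strings
centered at the degree $d+j$. A nonzero homomorphism of degree zero from a
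string occupying the degrees $[a,b]$ to one occupying $[a',b']$ exists only
if $a' \leq a$ and $b' \leq b$. So a homomorphism cannot raise the center.

Three facts follow. First, the filtration
$P_j = \bigoplus_{j' \leq j} H_{j'}$ depends only on the graded module $H$.
Second, $\eta P_j \subset P_{j+2}$. Third, the Poincar\'e pairing, viewed
as a homomorphism from $H$ to its dual, vanishes on $H_j \times H_{j'}$ for
$j+j'<0$.

Denote by $\eta_2$ the component of $\eta$ that maps each $H_j$ to
$H_{j+2}$. It commutes with $\Omega$.

{\bf 2. The operator $\Omega + \eta_2$ satisfies the hard Lefschetz
theorem.}

In large characteristic there is an isomorphism of rings
$H \otimes \Ql \cong H^*(X_\F, \Ql)$ respecting $\Omega$ and $\eta$, and
$\eta$ remains ample. By Theorem~\ref{Thm:BBD}~(i),~(ii) and Step~1, it
identifies $P_j$ with the perverse filtration of $\pi_\F$. Then
Theorem~\ref{Thm:BBD}~(iii) says that
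$\eta_2^j : H_{-j} \rightarrow H_j$ is an isomorphism for all $j \geq 0$.

Give $H_j \cap H^m(X)$ the bidegree $(m-d-j, \, j)$. The commuting
operators $\Omega$ and $\eta_2$ have bidegrees $(2,0)$ and $(0,2)$, and
each satisfies the hard Lefschetz theorem for its own grading. They make
$H$ into a representation of ${\mathfrak{sl}}_2 \times {\mathfrak{sl}}_2$.
Restricting to the diagonal, we see that $N_0 = \Omega + \eta_2$ induces
isomorphisms $N_0^r : H^{d-r}(X) \rightarrow H^{d+r}(X)$.

{\bf 3. The operator $\eta_2$ kills $IH^*(K)$.}

The class $\eta$ acts through a morphism $A_X \rightarrow A_X[2]$. Its
component from $\IC_K$ to a summand with $j=2$ is, up to a shift, a
morphism
$$
\IC_K[d] \rightarrow
\IC(\overline K_\Gamma, \cV_\Gamma^k)[\dim K_\Gamma],
$$
where $\Gamma$ has ghosts. The target vanishes on the dense stratum of $K$.
On any other stratum $T$, by~(\ref{Eq:IC}), the restriction of the source
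lives in degrees $< -\dim T$, while the corestriction of the target lives
in degrees $\geq -\dim T$. Hence the morphism is zero.

{\bf 4. Passing to the limit.}

For $t>0$ let $g_t$ act on $H_j$ by $t^j$, and put
$$
N_t = g_t^{-1} (\Omega + t^2 \eta) \, g_t, \qquad
\langle u,v \rangle_t = \int_X g_t u \cdot g_t v.
$$
By Step~1, as $t \rightarrow 0$ the operator $N_t$ tends to $N_0$, and the
pairing tends to a pairing $\langle \; , \, \rangle_0$. The latter is
nondegenerate, because $\dim H_j = \dim H_{-j}$ and so $\det g_t = 1$. For
all $t \geq 0$, the operator $N_t$ has type $(1,1)$ and is self-adjoint for
$\langle \; , \, \rangle_t$.

Let $a+b = m = d-r$. Consider the Hermitian form
$$
h_t(u,v) = (-1)^{m(m-1)/2} \; i^{a-b} \,
\langle u, N_t^r \, \overline v \rangle_t
$$
on the space $\Pi_t = H^{a,b} \cap \ker N_t^{r+1}$.

For $t>0$ the class $\Omega + t^2 \eta$ is ample, since $\Omega$ is nef.
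The map $g_t$ preserves the Hodge decomposition. Hence $h_t$ is positive
definite by the Hodge--Riemann relations on the projective orbifold $X$.

For all $t \geq 0$ the operator $N_t$ satisfies the hard Lefschetz theorem.
So the spaces $\Pi_t$ have constant dimension and vary continuously up to
$t=0$, and $h_0$ is positive semidefinite. It is also nondegenerate,
because the Lefschetz decomposition for $N_0$ is orthogonal. Thus $h_0$ is
positive definite.

Finally, let $u$ be as in the theorem. By Step~3, $N_0$ coincides with
$\Omega$ on $IH^*(K)$, so $u \in \Pi_0$. On $H_0$ the pairing
$\langle \; , \, \rangle_0$ is the Poincar\'e pairing. Therefore the
required inequality is $h_0(u,u) > 0$. \qed

\bigskip

This completes the proof of Theorem~\ref{Thm:Hodge}.

\end{document}
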